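\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\diam}{\operatorname{diam}}

\title{Flat tori and hyperbolic surfaces in the 3-sphere.\\
Antipodal points, rigidity, and nets of Dupin cyclides.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every closed surface immersed in the unit 3-sphere with Gaussian curvature $K<1$ is shown to contain a pair of antipodal points. For flat tori this proves the diameter conjecture, which goes back to Enomoto, Kitagawa and Weiner, and it implies that the Clifford tori are rigid. A flat torus in the 3-sphere therefore has intrinsic diameter at least $\pi$. We show that this bound is sharp in every conformal class, and that among flat tori with two independent periods shorter than $2\pi$, exactly the Clifford tori and those of diameter greater than $\pi$ can be immersed isometrically. The obstruction comes from exchanging points and great spheres in Lie geometry. The immersions are obtained by smoothing $C^1$-surfaces glued from four patches of Dupin cyclides. We also prove that every closed connected embedded hyperbolic surface in projective 3-space is isotopic to a quadric.
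\end{abstract}

\section{Introduction}

The isometric immersion problem asks which metrics can be realized in a given space, and in how many ways. This paper treats flat tori in the unit sphere $\S^3$. The basic examples are the \emph{Clifford tori}
\[
\S^1(r_1)\times \S^1(r_2)\subset\S^3,\qquad r_1^2+r_2^2=1,
\]
which are Dupin cyclides. Flat surfaces in $\S^3$ are locally very flexible: Bianchi \cite{Bi} described them by two functions of one variable. Yau \cite{Yau} asked for a classification of the flat tori. Pinkall \cite{Pi} found one in every conformal class, and Kitagawa \cite{Ki1} and Weiner \cite{We} described all of them by pairs of closed spherical curves.

This description does not say whether a Clifford torus has a second isometric immersion. Enomoto, Kitagawa and Weiner \cite{EKW} proved that an isometric immersion of a Clifford torus is standard if its image contains two antipodal points, that is, if its extrinsic diameter is $\pi$. The \emph{diameter conjecture} states that every flat torus immersed in $\S^3$ contains such a pair (see \cite{KU}). The earlier results known to us are the following:
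\begin{itemize}
\item Clifford tori have no nontrivial isometric \emph{deformations} \cite{Ki2}.
\item \emph{Embedded} flat tori are invariant under the antipodal map \cite{Ki3}, see also \cite{DS}.
\item The conjecture holds if the \emph{mean curvature} does not change sign \cite{KU}, and under a topological condition on the pair of curves \cite{EKU}.
\end{itemize}

We prove the conjecture, and with it the rigidity of the Clifford tori (Theorems~\ref{thm:antipodal} and~\ref{thm:rigid}). The proof uses only the inequality $K<1$. Flatness and the pair of curves play no role in it.

Our approach uses two ideas. The first, which belongs to classical Lie geometry and also appears in the work of Bobenko and Huhnen-Venedey on cyclidic nets \cite{BH}, is to regard a surface as a family of contact elements, so that its points and its tangent planes have the same status. After points and great spheres are exchanged, two antipodal points become one great sphere that touches a torus with both orientations. We show that \emph{every} immersed torus has such a sphere (Theorem~\ref{thm:villarceau}). Otherwise there would be a symmetric two-parameter family of nonsingular sections, and the topology of curves on a torus excludes this. The cohomological step is the classical one from theorems of Borsuk--Ulam type \cite{Ya}.

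The second idea, taken from \cite{BH}, is to build $C^1$-surfaces from patches of Dupin cyclides by carrying one frame through a net. In \cite{BH} the patches are bounded by curvature lines. We bound them by Villarceau circles, so that our nets are also piecewise doubly ruled surfaces like those of \cite{HR}. Four patches already close up to a flat torus, and this torus can be smoothed without changing its metric. Together with the obstruction this gives an exact criterion (Theorem~\ref{thm:existence}): \emph{a flat torus whose lattice is generated by vectors shorter than $2\pi$ admits an isometric immersion into $\S^3$ if and only if its diameter exceeds $\pi$ or it is isometric to a Clifford torus.} All flat tori without closed geodesics shorter than $14\pi$ admit one as well. We do not decide existence for all the remaining lattices.

The last section concerns a problem of Arnold \cite{Ar}, who asked to what extent a closed hyperbolic surface in $\RP^3$ resembles a quadric, and in particular whether it separates two lines. Khovanskii and Novikov \cite{KN} proved the latter for boundaries of convex-concave bodies. Without any convexity assumption we show that such a surface has the isotopy type of a quadric, and that its plane sections have the same topology as those of a quadric (Theorem~\ref{thm:arnold}). The existence of the two lines is not proved here.

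The classical facts that we use are stated in Appendix~\ref{app}.

\paragraph{Notations.}
Maps are $C^\infty$ unless stated otherwise. The scalar product of $\R^4$ is $\langle\cdot,\cdot\rangle$, and $q^\perp\subset\S^3$ is the great sphere orthogonal to $q\in\S^3$. By the Gauss equation, $K-1$ is the product of the principal curvatures. So $K<1$ means that the second fundamental form is indefinite, and we call such a surface \emph{hyperbolic}. A set $X\subset\S^3$ is \emph{symmetric} if $X=-X$. A bar denotes images in $\RP^3$, and $w$ is the generator of $H^1(\RP^3;\Z/2)$. A closed curve on a surface is \emph{essential} if it is not null-homotopic. The symbol $\diam$ refers to the intrinsic diameter.

\section{Villarceau spheres}

\subsection{Exchanging points and great spheres}

Let $f:M\to\S^3$ be an immersed surface with unit normal $\nu:M\to\S^3$. Its contact elements are the lines of the Lie quadric spanned by $(f,1,0)$ and $(\nu,0,1)$. Exchanging the last two coordinates is a Lie transformation, and it exchanges the roles of $f$ and $\nu$.

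\begin{lemma}[Polar surface]\label{lem:polar}
If $f$ is hyperbolic, then $\nu$ is a hyperbolic immersion with unit normal $f$.
\end{lemma}

\begin{proof}
The shape operator is invertible, so $d\nu$ is injective and has the same image as $df$. The vector $f$ is orthogonal to $\nu$ and to this image. Both surfaces have the second fundamental form $-\langle df,d\nu\rangle$.
\end{proof}

The same transformation sends the antipodal points $q$ and $-q$ to the two orientations of $q^\perp$. This leads to the following notion.

\begin{definition}[Villarceau sphere]
Let $g$ be an immersed surface in $\S^3$ with unit normal $n$. A great sphere $q^\perp$ is a \emph{Villarceau sphere} of $g$ if $n$ takes both values $q$ and $-q$.
\end{definition}

The name refers to the planes which cut a torus of revolution in its Villarceau circles. They touch the torus at two points with opposite normals. Every tangent great sphere of a Clifford torus is a Villarceau sphere.

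\subsection{Families of sections of a torus}\label{sub:sections}

Let $g:T\to\S^3$ be an immersed torus with unit normal $n$. For $q\in\S^3$ put
\[
h_q=\langle g,q\rangle:T\to\R,\qquad Z_q=h_q^{-1}(0).
\]
The vectors $g(p)$, $n(p)$ and the tangent plane at $p$ are mutually orthogonal and span $\R^4$. Hence
\begin{equation}\label{eq:singular}
h_q(p)=0\ \text{ and }\ dh_q(p)=0\quad\Longleftrightarrow\quad q=\pm n(p).
\end{equation}

Let $\Sigma\subset\S^3$ be a connected symmetric submanifold, possibly an open set, which is disjoint from $n(T)$. For $q\in\Sigma$ the set $Z_q$ is a finite union of disjoint embedded circles, and $h_q$ changes sign across each of them. If $q'$ is close to $q$, then $Z_{q'}$ consists of one parallel circle in a thin tubular neighborhood of each component of $Z_q$.

\begin{lemma}\label{lem:essential}
For each $q\in\Sigma$ the set $Z_q$ has essential components. Their homology class $\pm m\in H_1(T;\Z)$ is primitive and does not depend on $q$.
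\end{lemma}

\begin{proof}
Disjoint essential embedded circles on a torus have the same primitive class up to sign. Their number and their class are locally constant in $q$, hence constant on $\Sigma$.

Suppose that the number is zero. Then each component of $Z_q$ bounds a disc, and any two of these discs are nested or disjoint. So exactly one component of $T\setminus Z_q$ contains an essential loop, namely the complement of the maximal discs. Let $\sigma(q)$ be the sign of $h_q$ on it. An essential loop on which $h_q$ has this sign keeps the sign for nearby $q$. Thus $\sigma$ is constant on $\Sigma$. But $h_{-q}=-h_q$ gives $\sigma(-q)=-\sigma(q)$.
\end{proof}

Let $C\to T$ be the covering by a cylinder that belongs to the subgroup $\Z m$, and call one end of $C$ the upper end. We denote the lift of $h_q$ by the same symbol. The essential components of $Z_q$ lift to a locally finite periodic family $E_q$ of disjoint circles, each of which separates the two ends. So $E_q$ is ordered like the integers. We write $\gamma^+$ for the successor of $\gamma\in E_q$.

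For $q'$ near $q$ the tubular neighborhoods identify $E_{q'}$ with $E_q$, preserving the order. Moreover $E_{-q}=E_q$. The sets $E_q$ are therefore the fibres of a principal $\Z$-bundle
\begin{equation}\label{eq:bundle}
E\longrightarrow\bar\Sigma,
\end{equation}
on which $1\in\Z$ acts by $\gamma\mapsto\gamma^+$.

\begin{proposition}\label{prop:square}
The class $w^2$ vanishes on $\bar\Sigma$.
\end{proposition}

\begin{proof}
For $\gamma\in E_q$ let $\varepsilon(q,\gamma)$ be the sign of $h_q$ just above $\gamma$. Inside the annulus between $\gamma$ and $\gamma^+$, the zero set of $h_q$ consists of finitely many circles that bound discs. They do not separate the two boundary circles. So $h_q$ has the same sign just above $\gamma$ and just below $\gamma^+$. Since it changes sign across $\gamma^+$, we have
\[
\varepsilon(q,\gamma^+)=-\varepsilon(q,\gamma),\qquad\text{and clearly}\qquad
\varepsilon(-q,\gamma)=-\varepsilon(q,\gamma).
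\]
By the second equation, the map
\[
E\to\Sigma,\qquad (\bar q,\gamma)\mapsto\varepsilon(q,\gamma)\,q
\]
is well defined. It is continuous, and by the first equation it is equivariant with respect to $\Z\to\Z/2$. Hence the monodromy $\pi_1(\bar\Sigma)\to\Z/2$ of the double covering $\Sigma\to\bar\Sigma$ factors through $\Z$.

This monodromy is the restriction of $w$. So $w|_{\bar\Sigma}$ is pulled back by a map $\bar\Sigma\to\S^1$, and its square is zero.
\end{proof}

\subsection{Existence of Villarceau spheres and antipodal points}

\begin{lemma}\label{lem:separate}
Let $Y\subset\S^3$ be compact with $Y\cap(-Y)=\emptyset$. Then there is a closed connected symmetric surface $\Sigma\subset\S^3\setminus Y$ such that $w^2\neq0$ on $\bar\Sigma$.
\end{lemma}

\begin{proof}
Choose a smooth odd function $s:\S^3\to\R$ which is positive on $Y$. After adding a small generic linear function, $0$ is a regular value of $s$. An odd function is a section of the line bundle over $\RP^3$ with first Stiefel--Whitney class $w$. Its zero set $N\subset\RP^3$ is therefore a closed surface which is Poincar\'e dual to $w$, and
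\[
w^2[N]=w^3[\RP^3]=1.
\]
Let $\bar\Sigma$ be a component of $N$ on which $w^2\ne0$. Then $w\neq0$ on $\bar\Sigma$, so its preimage $\Sigma$ is connected.
\end{proof}

\begin{theorem}[Villarceau spheres]\label{thm:villarceau}
Every torus immersed in $\S^3$ has a Villarceau sphere.
\end{theorem}

\begin{proof}
Otherwise Lemma~\ref{lem:separate} applies to $Y=n(T)$. The resulting surface $\Sigma$ contradicts Proposition~\ref{prop:square}.
\end{proof}

\begin{theorem}[Antipodal points]\label{thm:antipodal}
Let $f:M\to\S^3$ be an immersion of a closed connected surface with $K<1$. Then $f(p')=-f(p)$ for some $p,p'\in M$. In particular, every flat torus immersed in $\S^3$ has extrinsic diameter $\pi$.
\end{theorem}

\begin{proof}
After passing to a double covering, $M$ is oriented and $f$ has a unit normal $\nu$. The directions of positive principal curvature form a line field, so $M$ is a torus. By Lemma~\ref{lem:polar}, $g=\nu$ is an immersed torus with unit normal $n=f$. Now apply Theorem~\ref{thm:villarceau}.
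\end{proof}

\begin{remark}
The dimension matters. Cartan's isoparametric hypersurfaces in $\S^4$ are the level sets $\{F=c\}$, $|c|<1$, of a cubic form. For $c\ne0$ they contain no antipodal points, although their second fundamental form is nondegenerate and indefinite.
\end{remark}

\section{Flat tori}

We write a flat torus as $M=\R^2/\Lambda$ and choose a reduced basis $A,B$ of $\Lambda$. The angle $\omega$ between $A$ and $B$ lies in $[\pi/3,\pi/2]$, and $\diam M$ is the circumradius of the triangle $(0,A,B)$, see Appendix~\ref{app}. The torus $M$ is isometric to a Clifford torus exactly if $\Lambda$ is rectangular and $\diam M=\pi$.

\subsection{Rigidity of the Clifford tori}

\begin{theorem}[Flat tori of least diameter]\label{thm:rigid}
Let $f:M\to\S^3$ be an isometric immersion of a flat torus. Then $\diam M\ge\pi$. If equality holds, then $M$ is isometric to a Clifford torus, and $f$ is its standard embedding followed by an isometry of $\S^3$.
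\end{theorem}

Once antipodal points are known to exist, the last assertion is the theorem of \cite{EKW}. We include its short proof.

\begin{proof}
Take $p,p'$ as in Theorem~\ref{thm:antipodal}. Since $f$ does not increase distances, $\diam M\ge d(p,p')\ge\pi$.

Suppose that $\diam M=\pi$. Then a lift of $p$ to $\R^2$ is the circumcenter of a Delaunay triangle formed by three lifts of $p'$. The three radii are mapped to curves of length $\pi$ between antipodal points, which are halves of great circles. So all three radii start in asymptotic directions. The second fundamental form at $p$ has only two null lines, hence two of the radii are opposite. The triangle is right-angled and $\Lambda$ is rectangular. Thus $M$ is isometric to a Clifford torus.

The lift of $p$ is now the center of a rectangle, and the same argument applies to all four half-diagonals. So the two closed diagonal geodesics through $p$ are asymptotic curves. Take the coordinates \eqref{eq:chebyshev} with origin at $p$. Both axes are geodesics, so $\theta$ is constant on them. Since $\theta_{xy}=0$, it is constant everywhere.

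It follows that the second fundamental form is parallel, has determinant $-1$, and has the two diagonal directions as null directions. These properties determine it up to sign. They also hold for the standard embedding, so the two immersions are congruent by Bonnet's theorem.
\end{proof}

\subsection{Nets of Clifford patches}

Identify $\R^4$ with the quaternions, and $\R^2$ with the oriented plane $\Pi$ spanned by $\mathbf i$ and $\mathbf j$.

\begin{definition}[Clifford patch]
Let $a,b\in\S^3$, and let $e,e'\in\Pi$ be linearly independent unit vectors. A \emph{Clifford patch} is the restriction of
\[
(s,t)\mapsto a\exp(se)\exp(te')\,b
\]
to a rectangle $[0,s_0]\times[0,t_0]$. Its \emph{frame} at the vertex $ab$ is $(a\mathbf ib,\,a\mathbf jb,\,a\mathbf kb)$.
\end{definition}

The unit normal of the patch is $a\exp(se)\,\mathbf k\exp(te')\,b$. Both fundamental forms have constant coefficients, so the patch lies on a Clifford torus. Its parameter lines are great circles, the Villarceau circles of this Dupin cyclide.

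Along an edge of the patch the frame is carried forward by $a\mapsto a\exp(s_0e)$ or by $b\mapsto\exp(t_0e')\,b$. These two operations commute. As in \cite{BH}, one initial frame therefore propagates consistently through a whole net. The next statement covers such nets as well as their smooth counterparts, for which it is Bianchi's construction.

\begin{proposition}[Flat tori from frames]\label{prop:net}
Let $u,v:\R\to\Pi$ be $1$-periodic maps, both real analytic or both step functions, with
\begin{equation}\label{eq:transversal}
\det(u(x),v(y))>0\qquad\text{for all }x,y.
\end{equation}
Define $a,b:\R\to\S^3$ by $a'=au$, $b'=vb$ and $a(0)=b(0)=1$. Suppose that
\[
a(1)=b(1)=1,\qquad \int_0^1u=A,\qquad\int_0^1v=B.
\]
Then $(x,y)\mapsto a(x)b(y)$ parametrizes an isometric immersion of $\Pi/(\Z A+\Z B)$. It is real analytic in the first case. In the second case it is a $C^1$-immersion composed of Clifford patches.
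\end{proposition}

\begin{proof}
Put $D(x,y)=\int_0^xu+\int_0^yv$. By \eqref{eq:transversal}, integrals of $u$ and of $v$ over nondegenerate intervals are linearly independent. So $D:\R^2\to\Pi$ is injective. It differs from the invertible linear map $xA+yB$ by a periodic map, so it is a homeomorphism which turns integer translations into translations by $\Z A+\Z B$. It is a local diffeomorphism wherever $u$ and $v$ are smooth.

The curves $a$ and $b$ are $1$-periodic, so $F=(ab)\circ D^{-1}$ descends to the torus. From $d(ab)=a\,(u\,dx+v\,dy)\,b$ we get
\[
dF(\xi)=a\,\xi\,b,\qquad\xi\in\Pi.
\]
This is a linear isometry, and it is continuous across the jumps of $u$ and $v$. On each rectangle where $u$ and $v$ are constant, $ab$ is a Clifford patch up to a rescaling of the parameters.
\end{proof}

\paragraph{A closed net with four patches.}
Let $0<|A|<2\pi$ and define $\alpha\in(0,\pi/2)$ by $|A|=2\pi\cos\alpha$. Then $A=\pi(e_-+e_+)$, where $e_\pm$ are the unit vectors at angles $\pm\alpha$ from $A$. Put
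\begin{equation}\label{eq:step}
u=2\pi e_-\ \text{ on }[0,\tfrac12),\qquad u=2\pi e_+\ \text{ on }[\tfrac12,1).
\end{equation}
Then $\int_0^1u=A$ and $a(1)=\exp(\pi e_-)\exp(\pi e_+)=(-1)^2=1$.

Define $v$ in the same way from a vector $B$ with $|B|=2\pi\cos\beta$. Let $\omega\in(0,\pi/2]$ be the angle from $A$ to $B$. The angles from the values of $u$ to those of $v$ are $\omega\pm\alpha\pm\beta$. So \eqref{eq:transversal} holds if
\begin{equation}\label{eq:angles}
\alpha+\beta<\omega.
\end{equation}
In this case four Clifford patches form a flat $C^1$-torus with lattice $\Z A+\Z B$.

\subsection{Smoothing the nets}

The computation in the next proof is familiar from the control theory of a ball rolling on a plane.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $u$ be the step function \eqref{eq:step}, and let $\Gamma\subset\Pi$ be an open convex cone containing $e_-$ and $e_+$. Then there is a $1$-periodic trigonometric polynomial with values in $\Gamma$ which has the same integral and the same end point $a(1)$ as $u$.
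\end{lemma}

\begin{proof}
The map
\[
\Phi:L^1([0,1],\Pi)\to\S^3\times\Pi,\qquad u\mapsto\Big(a(1),\int_0^1u\Big)
\]
is of class $C^1$. At the function \eqref{eq:step} we have $a(1)=1$, and the derivative is
\[
\delta u\mapsto\Big(\int_0^1a\,\delta u\,a^{-1},\ \int_0^1\delta u\Big).
\]

We show that it is surjective. Let $(\mu,\rho)$ be orthogonal to its image, where $\mu$ is an imaginary quaternion and $\rho\in\Pi$. Then $a^{-1}\mu a+\rho$ is orthogonal to $\Pi$ for all $x$, so the projection of $a^{-1}\mu a$ to $\Pi$ is constant. For $x\in[0,\frac12]$ the vector $a^{-1}\mu a$ makes a full turn about the axis $e_-\in\Pi$, starting at $\mu$. Its projection is constant only if $\mu\in\R e_-$. Since $a(\frac12)=-1$, the interval $[\frac12,1]$ gives $\mu\in\R e_+$ in the same way. Hence $\mu=0$, and then $\rho=0$.

Trigonometric polynomials are dense in $L^1$. So there is a $5$-dimensional space $W$ of them on which the derivative is bijective. The Fej\'er means $u_k$ of $u$ converge to $u$ in $L^1$. They take values in the compact segment $[2\pi e_-,2\pi e_+]\subset\Gamma$, because the Fej\'er kernel is nonnegative. For large $k$ the implicit function theorem gives $r_k\in W$ with $\Phi(u_k+r_k)=\Phi(u)$ and $r_k\to0$. The convergence is uniform since $\dim W<\infty$. So $u_k+r_k$ has values in $\Gamma$ for large $k$.
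\end{proof}

\begin{corollary}\label{cor:criterion}
Let $|A|=2\pi\cos\alpha$ and $|B|=2\pi\cos\beta$ with $\alpha,\beta\in(0,\pi/2)$. If the angle $\omega\le\pi/2$ between $A$ and $B$ satisfies \eqref{eq:angles}, then $\R^2/(\Z A+\Z B)$ has a real analytic isometric immersion into $\S^3$.
\end{corollary}

\begin{proof}
We may assume $\det(A,B)>0$. Apply Lemma~\ref{lem:smooth} with cones about $A$ and $B$ whose half-angles exceed $\alpha$ and $\beta$ but still have a sum less than $\omega$. The lemma applies to $v$ as well, since $b^{-1}$ satisfies $(b^{-1})'=b^{-1}(-v)$. The new functions satisfy the hypotheses of Proposition~\ref{prop:net}.
\end{proof}

\begin{theorem}[Existence of isometric immersions]\label{thm:existence}
Let $M=\R^2/\Lambda$ be a flat torus.
\begin{enumerate}[i)]
\item Suppose that $\Lambda$ is generated by vectors shorter than $2\pi$. Then $M$ has an isometric immersion into $\S^3$ if and only if $\diam M>\pi$ or $M$ is isometric to a Clifford torus.
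\item If $M$ has no closed geodesic shorter than $14\pi$, then it has an isometric immersion into $\S^3$.
\end{enumerate}
In both cases the immersion can be chosen real analytic.
\end{theorem}

\begin{proof}
\textit{i)} The condition is necessary by Theorem~\ref{thm:rigid}. Suppose that $R=\diam M>\pi$. The reduced basis satisfies $|A|,|B|<2\pi$. The triangle $(0,A,B)$ is not obtuse, so it contains its circumcenter. The radius through $0$ therefore divides $\omega$ into angles $\alpha_0,\beta_0\ge0$ with
\[
|A|=2R\cos\alpha_0,\qquad|B|=2R\cos\beta_0.
\]
From $R>\pi$ we get $\alpha<\alpha_0$ and $\beta<\beta_0$. So \eqref{eq:angles} holds, and Corollary~\ref{cor:criterion} applies.

\textit{ii)} Put $k=\lfloor|A|/2\pi\rfloor+1\ge8$. Then
\[
1>\frac{|A|}{2\pi k}\ge\frac78>\cos\frac\pi6.
\]
Define $l$ in the same way from $B$. For the vectors $A/k$ and $B/l$ we have $\alpha+\beta<\pi/3\le\omega$. So Corollary~\ref{cor:criterion} applies to a torus which is covered by $M$.
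\end{proof}

\begin{corollary}
In every conformal class, the infimum of the diameters of the flat tori that can be immersed isometrically into $\S^3$ is $\pi$. It is attained exactly in the rectangular classes.
\end{corollary}

\begin{proof}
For a reduced basis one has $|A|\le|B|\le|A-B|$, so neither $A$ nor $B$ is a diameter of the circumcircle. Thus $|A|,|B|<2\diam M$. If $M$ is scaled so that its diameter is slightly greater than $\pi$, then Theorem~\ref{thm:existence}\,i) applies. The rest is Theorem~\ref{thm:rigid}.
\end{proof}

\section{Hyperbolic surfaces in projective space}

Hyperbolicity is a projective property. For embedded surfaces in $\RP^3$, the bundle \eqref{eq:bundle} controls all plane sections. An embedded circle in a projective plane is an \emph{oval} if it is contractible, and a \emph{pseudoline} otherwise.

\begin{theorem}[Topology of hyperbolic surfaces]\label{thm:arnold}
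Let $\bar M\subset\RP^3$ be a closed connected embedded hyperbolic surface.
\begin{enumerate}[i)]
\item No plane is tangent to $\bar M$ at two points.
\item Every tangent plane meets $\bar M$ in two pseudolines that cross once. Every other plane meets it in one oval.
\item The surface $\bar M$ is isotopic to a ruled quadric.
\end{enumerate}
\end{theorem}

Let $M\subset\S^3$ be the preimage of $\ba M$. By Theorem~\ref{thm:antipodal} it is connected, hence it is a symmetric torus. If $\bar M$ were one-sided, it would be dual to $w$. Then $w$ would restrict to its first Stiefel--Whitney class, and $\chi(\bar M)\equiv w^2[\bar M]=1$ modulo $2$. Since $\chi(\bar M)=0$, the surface $\bar M$ is a two-sided torus.

Consequently the two components $U_1,U_2$ of $\S^3\setminus M$ are symmetric, and $\nu(-p)=-\nu(p)$. We apply Section~\ref{sub:sections} to the polar surface $g=\nu$, so that
\[
h_q=\langle\nu,q\rangle,\qquad Z_q=\{p\in M\mid\langle\nu(p),q\rangle=0\}.
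\]
By \eqref{eq:singular}, the set $Z_q$ is nonsingular for $q\notin M$. For $q\in M$ its only singular points are $\pm q$. They are transversal crossings, because the Hessian of $h_q$ at $q$ is the second fundamental form. Let $\pm m_i$ be the class given by Lemma~\ref{lem:essential} for $\Sigma=U_i$.

\begin{lemma}\label{lem:independent}
The classes $m_1$ and $m_2$ are linearly independent.
\end{lemma}

\begin{proof}
Let $\xi_i:H_1(U_i;\Z)\to\Z$ be the monodromy of the bundle \eqref{eq:bundle}, pulled back to $U_i$. Let $N_i>0$ be the number of essential components of $Z_q$ for $q\in U_i$.

Take a loop $c(t)$ in $M$, periodic in $t\in\R$, and push it slightly into $U_i$ to get a loop $q(t)$. Near $c(t)$ the set $Z_{q(t)}$ consists of the two arcs of a smoothed crossing. So there is a continuous path $z(t)\in Z_{q(t)}$ which stays close to $c(t)$.

Lift $c$ and $z$ to the cylinder $C$, and follow the circles of $E_{q(t)}$ continuously. The point $z(t)$ remains on the same circle, or between the same two consecutive circles. During one period, the lift of $c$ is moved by the deck transformation that shifts $E_{q(0)}$ by $\pm N_i\,(c\cdot m_i)$, where the dot is the intersection number. The circles themselves are shifted by $\xi_i(c)$. These shifts differ by a bounded amount after any number of periods, so
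\[
\xi_i(c)=\pm N_i\,(c\cdot m_i).
\]

Thus $c\mapsto c\cdot m_i$ vanishes on the kernel of $H_1(M)\to H_1(U_i)$. By the Mayer--Vietoris sequence, these two kernels span $H_1(M)$. If $m_1=\pm m_2$, then $m_1$ would have zero intersection with every class, which is impossible.
\end{proof}

\begin{lemma}\label{lem:single}
For $q\notin M$ the set $\bar Z_q$ is a single essential circle on $\bar M$. For $q\in M$ it consists of two circles that cross once.
\end{lemma}

\begin{proof}
Let $q\in M$. The component $G$ of $\bar Z_q$ through $\bar q$ is a wedge of two loops, and all other components are circles. For nearby $q'\notin M$, the set $\bar Z_{q'}$ consists of a smoothing of $G$ and of parallels of these circles. By Lemma~\ref{lem:independent}, $\bar Z_q$ carries two independent homology classes.

If each loop of $G$ joined two adjacent branches at $\bar q$, then all cycles in $\bar Z_q$ would have pairwise intersection number zero. So the two loops cross at $\bar q$. Either smoothing of $G$ is then a single essential circle. The other components of $\bar Z_q$ are null-homotopic, since they miss $G$.

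Consider the connected manifold of pairs $(p,q)\in M\times\S^3$ with $p\in Z_q$, which is a $2$-sphere bundle over $M$. The pairs for which $\bar p$ lies on a nonsingular null-homotopic component of $\bar Z_q$ form an open subset. Its complement is nonempty, and it is open by the preceding paragraph. So there are no null-homotopic components at all. This proves the claim for $q$ on and near $M$, and hence on all of $U_1$ and $U_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arnold}]
\textit{i)} Fix $p\in M$, and put $H=\nu(p)^\perp$ and $X=M\cap H$. The curve $X$ is smooth except for finitely many transversal crossings, which are the points of tangency. We claim that the projective plane $\bar H$ contains two essential loops in $\bar X$ which meet only at $\bar p$, and that every loop in $\bar X$ which is essential in $\bar H$ passes through $\bar p$. If $\bar H$ were tangent at a second point, then the claim for that point would force both loops through it. So the claim proves i).

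For $q\in H\setminus X$ we have $p\in Z_q$. Orient the component of $Z_q$ through $p$ so that $h_q>0$ on its left, and let $\kappa(q)$ be its homology class. By Lemma~\ref{lem:single}, $\kappa(q)$ is a vertex of the square
\[
m_1,\quad m_2,\quad -m_1,\quad -m_2.
\]
The function $\kappa$ is locally constant and odd.

Let $q_0\in X\setminus\{\pm p\}$. Then $p$ is a nonsingular point of $Z_{q_0}$. So for $q$ in a small ball about $q_0$ in $\S^3$, the set $Z_q$ has a single arc near $p$. The class of the oriented component containing this arc is constant on each side of $M$ in the ball. Hence $\kappa$ takes exactly two values near $q_0$, and they span an edge of the square. We label $q_0$ by this edge. The label is locally constant on $X\setminus\{\pm p\}$.

In this way each loop in the annulus $H\setminus\{\pm p\}$ which is transversal to $X$ gets a winding number around the square. Since only one edge occurs near any point, this number is a homotopy invariant. A path from $q$ to $-q$ followed by its antipodal image has an odd winding number. So a small circle about $p$ has a nonzero winding number. It crosses $X$ only four times, hence the four branches at $p$ carry the four different labels. The same is true at $-p$.

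For each label, the points with this label together with $\pm p$ form a graph whose only vertices of odd valence are $p$ and $-p$. This graph contains an arc from $p$ to $-p$. Take such arcs for two adjacent edges of the square. They project to essential loops $\ell_1,\ell_2$ in $\bar H$.

The antipodal map exchanges opposite labels, so $\ell_1\setminus\{\bar p\}$ and $\ell_2\setminus\{\bar p\}$ lie in different components of $\bar X\setminus\{\bar p\}$. Every essential loop in $\bar H$ meets both $\ell_1$ and $\ell_2$. If it lies in $\bar X$, it must therefore pass through $\bar p$. This proves the claim.

\textit{ii)} By i) and Lemma~\ref{lem:polar}, the polar surface is again an embedded hyperbolic surface in $\RP^3$. Its polar surface is $\bar M$. Applied to it, Lemmas~\ref{lem:independent} and~\ref{lem:single} describe the plane sections of $\bar M$.

A tangent section consists of two circles that cross once, so both are pseudolines. Any other section is a single circle which is essential on $\bar M$, and two independent classes occur. This circle separates its plane because $\bar M$ separates $\RP^3$. So it is an oval.

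\textit{iii)} Each of these ovals bounds a disc in its plane whose interior misses $\bar M$. Compressing $\bar M$ along the disc gives a sphere, which bounds a ball because $\RP^3$ is irreducible. The torus $\bar M$ does not lie in a ball, since $M$ is connected. So the side of $\bar M$ that contains the disc is a solid torus, with the oval as a meridian.

A solid torus has only one meridian class up to sign, and two independent classes occur. Thus both sides of $\bar M$ are solid tori. Such a torus is unique up to isotopy by Bonahon's theorem, and a ruled quadric is one.
\end{proof}

\begin{remark}
Embedded flat tori in $\S^3$ are symmetric \cite{Ki3}, so Theorem~\ref{thm:arnold} applies to them. In particular, the polar surface of an embedded flat torus is embedded.
\end{remark}

\appendix
\section{Classical background}\label{app}

\paragraph{Lie geometry of $\S^3$.}
Equip $\R^4\oplus\R^2$ with the quadratic form $|x|^2-s^2-t^2$. The oriented sphere with center $q\in\S^3$ and signed radius $r$ corresponds to the point $[(q,\cos r,\sin r)]$ of the associated projective quadric, the Lie quadric. Points have $r=0$, and oriented great spheres have $r=\pi/2$. Two spheres touch with the same orientation if their vectors are orthogonal. Contact elements are the lines on the quadric, and Lie transformations are induced by the isometries of the form. See \cite{Ce}.

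\paragraph{Asymptotic coordinates.}
An isometric immersion of the Euclidean plane into $\S^3$ has global coordinates $(x,y)\in\R^2$ in which, for a suitable choice of the normal,
\begin{equation}\label{eq:chebyshev}
\mathrm I=dx^2+2\cos\theta\,dx\,dy+dy^2,\qquad
\mathrm{II}=2\sin\theta\,dx\,dy,\qquad\theta_{xy}=0,
\end{equation}
with $0<\theta<\pi$. The coordinate lines are the asymptotic curves. Up to sign, their geodesic curvatures are $\theta_x$ and $\theta_y$. See \cite[Chapter 7]{Sp}.

\paragraph{Plane lattices.}
Every lattice has a reduced basis, that is, a basis with $|A|\le|B|$ and $0\le\langle A,B\rangle\le|A|^2/2$. It realizes the two successive minima. The triangle $(0,A,B)$ is not obtuse, and it is right-angled exactly if the lattice is rectangular. Its translates and their negatives form a Delaunay triangulation. The points farthest from the lattice are the circumcenters of these triangles, so the diameter of the torus is their circumradius.

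\paragraph{Bonahon's theorem.}
In a lens space, any two embedded tori which bound solid tori on both sides are isotopic \cite{Bo}.

\end{document}
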